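\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cL{\mathcal L}
\def\bP{\mathbf P}\def\bE{\mathbf E}
\def\eps{\varepsilon}\def\Pe{\mathrm{Pe}}\def\ii{\mathrm i}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title{Random Walks in Doubly Stochastic Random Environment:\\ Gaussian or Superdiffusive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a dichotomy for random walks on $\Z^d$ in an arbitrary ergodic, elliptic, doubly stochastic environment with bounded rates and no mean drift. Either the quenched local central limit theorem holds in total variation, or the heat kernel is almost surely $o(t^{-d/2})$ uniformly in space, so that the walk is superdiffusive. A relaxed form of the $\cH_{-1}$-condition is necessary and sufficient for the first case. In particular a diffusive bound implies the central limit theorem, which answers a question of Kozma and T\'oth. We also prove two converses to their theorem. The $\cH_{-1}$-condition itself is necessary unless the flow is intermittent, and in the plane every delocalized stream function, such as that of the uniform six-vertex model, makes the walk superdiffusive. Examples show that the Gaussian case implies neither a diffusive bound on the variance nor, for $d\ge3$, tightness of the paths.

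\medskip\noindent
{\sc MSC2020: 60F05, 60K37, 35B27}

\medskip\noindent
{\sc Key words and phrases:} random walk in random environment, incompressible flow, local limit theorem, superdiffusion, harmonic coordinates.
\end{abstract}

\section{Introduction: setup and main results}

Random walk in doubly stochastic random environment is the lattice model of a diffusing particle carried by a steady incompressible flow. The basic problem, which goes back to Kozlov \cite{Koz}, is to decide for which flows the displacement obeys the central limit theorem. Sufficient conditions have been improved over four decades, and anomalous behaviour has been found in particular models. Here we give a necessary and sufficient condition, and show that the walk is superdiffusive whenever it fails.

\subsection{The random walk and the $\cH_{-1}$-condition}

Fix $d\ge2$ and an ergodic measure preserving action $(\tau_x)_{x\in\Z^d}$ on a standard probability space $(\Omega,\pi)$. We write
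\[
\pi(f)=\int f\,d\pi,\qquad T_xf=f\circ\tau_x,\qquad \nabla_x=T_x-I,\qquad \cE=\{\pm e_1,\dots,\pm e_d\}.
\]
The norm of $\cL^r=\cL^r(\Omega,\pi)$ is $\|\cdot\|_r$. Let $p_k:\Omega\to[0,s^*]$, $k\in\cE$, be measurable. In the environment $\omega$ the walk $X(t)$ starts at $0$ and jumps from $x$ to $x+k$ at rate $p_k(\tau_x\omega)$. Its quenched law is $\bP_\omega$ and its annealed law is $\bP=\int\bP_\omega\,d\pi$. The quenched transition probabilities are $q_t(x,y)$, and $q_t(x)=q_t(0,x)$. Put
\[
p_k^*=T_kp_{-k},\qquad s_k=\tfrac12(p_k+p_k^*),\qquad v_k=\tfrac12(p_k-p_k^*),\qquad \varphi=\sum_{k\in\cE}kv_k .
\]
Thus $s_k=T_ks_{-k}$ is a field of conductances and $v_k=-T_kv_{-k}$ is a flow. Our \emph{standing assumptions} are bistochasticity, ellipticity and absence of mean drift:
\begin{equation}\label{standing}
\sum_{k\in\cE}v_k=0,\qquad s_k\ge s_*>0,\qquad \pi(v_k)=0 .
\end{equation}
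The rates $p_k$ may vanish, and no mixing is assumed.

For $f,g\in\cL^2$ let
\[
\|f\|_+^2=\sum_{k\in\cE}\|\nabla_kf\|_2^2,\qquad \|g\|_-=\sup\{\langle g,f\rangle:\|f\|_+\le1\},
\]
and let $\cH_{-1}=\{g\in\cL^2:\|g\|_-<\infty\}$.

\paragraph{$\cH_{-1}$-condition:} there is $C<\infty$ such that
\begin{equation}\label{H}
|\langle\varphi,f\rangle|\le C\|f\|_+\qquad\text{for all }f\in\cL^2 .
\end{equation}

Equivalently, the flow has a stationary square integrable stream tensor. Kozma and T\'oth \cite{KT} proved that \eqref{H} implies $\bE|X(t)|^2\le Ct$ and the central limit theorem in probability with respect to $\omega$. T\'oth \cite{T18} obtained the quenched central limit theorem for stream tensors in $\cL^{2+\eps}$.

Two problems were left open. It is asked in \cite{KT} whether the bound $\bE|X(t)|^2\le Ct$ alone implies the central limit theorem. In the other direction, superdiffusion is expected when \eqref{H} fails. The survey \cite{ICM} records that there is no general theorem of this kind, and no proof even for the six-vertex model.

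\subsection{The dichotomy}

Let $A=\sum_kv_k\nabla_k$ be the derivative along the flow, a bounded skew-adjoint operator on $\cL^2$.

\paragraph{Relaxed $\cH_{-1}$-condition:} there is $C<\infty$ such that
\begin{equation}\label{RH}
|\langle\varphi,f\rangle|\le C\big(\|f\|_++\|Af\|_-\big)\qquad\text{for all }f\in\cL^2 .
\end{equation}

A \emph{cocycle} is a family of integrable functions $\Theta(x)=\Theta(\omega,x)$, $x\in\Z^d$, with $\Theta(x+y)=\Theta(x)+T_x\Theta(y)$. Its \emph{slope} is the vector $m$ for which $\pi(\Theta(x))=m\cdot x$. It is \emph{harmonic} if $\sum_kp_k\Theta(k)=0$, that is, if $\Theta(\omega,\cdot)$ is harmonic for the walk. We say that the walk has \emph{harmonic coordinates} if there is a square integrable harmonic cocycle of every slope.

\begin{theorem}\label{thm:main}
Under \eqref{standing} exactly one of the following holds.

\smallskip\noindent
{\rm(G)} There is a deterministic matrix $\sigma^2\ge2s_*I$ such that for $\pi$-almost every $\omega$
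\begin{equation}\label{LLT}
\lim_{t\to\infty}\sum_{x\in\Z^d}|q_t(x)-\gamma_t(x)|=0,
\end{equation}
where $\gamma_t$ is the density of $\mathcal N(0,t\sigma^2)$, and the finite dimensional distributions of $T^{-1/2}X(T\,\cdot)$ under $\bP_\omega$ converge to those of Brownian motion with covariance $\sigma^2$. If $d=2$, the convergence holds in Skorokhod space.

\smallskip\noindent
{\rm(S)} For $\pi$-almost every $\omega$
\begin{equation}\label{S}
\lim_{t\to\infty}t^{d/2}\max_{x\in\Z^d}q_t(x)=0 .
\end{equation}

\noindent
Moreover, {\rm(G)}, the relaxed $\cH_{-1}$-condition \eqref{RH} and the existence of harmonic coordinates are equivalent.
\end{theorem}

In case (S) the mass of every ball of radius $K\sqrt t$ tends to zero, wherever the ball is centred. So there are no non-Gaussian limit laws on the diffusive scale, and the walk cannot be diffusive along one sequence of times and superdiffusive in probability along another. In particular the question of \cite{KT} has a positive answer.

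\begin{corollary}\label{cor}
If $\varlimsup_{t\to\infty}\bP(|X(t)|\le K\sqrt t)>0$ for some $K$, then {\rm(G)} holds. This applies whenever $\varliminf_{t\to\infty}t^{-1}\bE|X(t)|^2<\infty$.
\end{corollary}

\noindent{\bf Remark} on ellipticity. The answer remains positive, in probability with respect to $\omega$, if $s_k$ and $1/s_k$ are merely integrable; see the Appendix. With no ellipticity at all it is negative; see Section \ref{s:examples}.

\subsection{Necessity of the $\cH_{-1}$-condition}

The next two theorems verify (S) from the statistics of the flow alone. Let $\Delta=\sum_k\nabla_k$, and for $\lambda>0$ define
\begin{equation}\label{Pe}
G_\lambda=(\lambda-\Delta)^{-1},\qquad
N_\lambda g=\Big(\lambda|G_\lambda g|^2+\sum_{l\in\cE}|\nabla_lG_\lambda g|^2\Big)^{1/2},\qquad
\Pe_\lambda=\sum_{k\in\cE}N_\lambda v_k .
\end{equation}
The random variable $\Pe_\lambda$ is a local P\'eclet number: it measures the stream tensor cut off at length $\lambda^{-1/2}$. Condition \eqref{H} says that $\|\Pe_\lambda\|_2$ stays bounded as $\lambda\to0$.

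\begin{theorem}\label{thm:necessary}
If \eqref{H} fails, then {\rm(S)} holds unless $\Pe_\lambda/\|\Pe_\lambda\|_2\to0$ in probability as $\lambda\to0$. In particular, {\rm(G)} is equivalent to \eqref{H} if there is $C<\infty$ such that
\begin{equation}\label{revH}
\|g\|_2\le C\|g\|_1\quad\text{for all finite linear combinations $g$ of the functions }T_xv_k .
\end{equation}
\end{theorem}

In the plane there is a converse without moment assumptions. For $d=2$ the \emph{stream function} is the cocycle $H$ determined by
\[
T_xv_{e_1}=H(x)-H(x-e_2),\qquad T_xv_{e_2}=H(x-e_1)-H(x).
\]
We regard $H(x)$ as the height of the face $Q_x=x+[0,1]^2$. The flow along an edge is the height on its left minus the height on its right. Condition \eqref{H} says that $H(x)=T_xh-h$ with $h\in\cL^2$.

\begin{theorem}\label{thm:plane}
Let $d=2$. In case {\rm(G)} there is a measurable $h:\Omega\to\R$ with $H(x)=T_xh-h$. It satisfies $\pi(Jh^2)<\infty$, where the probability density $J$ is the Jacobian of the harmonic coordinates. In particular {\rm(S)} holds whenever the family $(H(x))_{x\in\Z^2}$ is not tight.
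\end{theorem}

Our last theorem marks the limits of these results. Taking $\eps(t)=1/t$ in it shows that \eqref{H} is not necessary in general, so the exception in Theorem \ref{thm:necessary} does occur. It also shows that the last assertion in (G) is special to the plane.

\begin{theorem}\label{thm:eddies}
Let $d\ge2$ and $0<\eps(t)\to0$. There is an environment with $s_k\equiv1$ and $|v_k|\le\frac12$ for which {\rm(G)} holds, although

\smallskip\noindent
(i) $\varlimsup_{t\to\infty}\bE|X(t)|^2/(\eps(t)t^2)=\infty$;

\smallskip\noindent
(ii) if $d\ge3$, the annealed laws of $T^{-1/2}X(T\,\cdot)$, $T\ge1$, are not tight in Skorokhod space.
\end{theorem}

\paragraph*{Structure of the paper.}
Section \ref{s:hilbert} collects preliminaries. Theorem \ref{thm:main} is proved in two halves. In Section \ref{s:extract} we extract harmonic coordinates from the gradient of any heat kernel which violates \eqref{S}. In Section \ref{s:llt} we show that harmonic coordinates imply \eqref{LLT}, with no a priori bound on the displacement. Sections \ref{s:peclet}--\ref{s:eddies} prove Theorems \ref{thm:necessary}--\ref{thm:eddies} and are independent of each other. Earlier results and the sources of the methods are discussed in Section \ref{s:history}, and examples in Section \ref{s:examples}.

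\section{Preliminaries in $\cL^2(\Omega,\pi)$}\label{s:hilbert}

\subsection{Operators and a priori bounds}

Let $B_R=\Z^d\cap[-R,R]^d$ and $\cA_R=|B_R|^{-1}\sum_{x\in B_R}T_x$. For lattice functions we also write $\nabla_yu(x)=u(x+y)-u(x)$.

The environment process $\eta(t)=\tau_{X(t)}\omega$ has generator $L=\sum_kp_k\nabla_k=-S+A$, where $S=-\sum_ks_k\nabla_k$. Its adjoint $L^*=\sum_kp_k^*\nabla_k=-S-A$ belongs to the \emph{reversed walk}, whose rates $p_k^*$ also satisfy \eqref{standing}. The generators of the two walks on $\Z^d$ are denoted by $L_\omega$ and $L^*_\omega$. They are adjoint with respect to counting measure, so $\partial_tq_t=L_\omega^*q_t$ and $\sum_xq_t(x,y)=1$. We have
\begin{equation}\label{dirichlet}
-\langle f,Lf\rangle=\tfrac12\sum_k\pi\big(s_k|\nabla_kf|^2\big)\ge\tfrac12s_*\|f\|_+^2 .
\end{equation}
Hence the stationary process $\eta$ is ergodic. By Birkhoff's theorem and bounded convergence, for bounded $f$,
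\begin{equation}\label{erg}
\frac1t\int_t^{2t}\bE_\omega f(\eta(s))\,ds\to\pi(f)\qquad\pi\text{-a.s.}
\end{equation}
The lattice version of \eqref{dirichlet} is $\frac d{dt}\|q_t\|_{\ell^2}^2\le-s_*\sum_k\|\nabla_kq_t\|_{\ell^2}^2$. Nash's inequality \cite{Nash}, applied to both walks, gives the familiar bounds (see also \cite{KT,T18})
\begin{equation}\label{nash}
\sup_{x,y}q_t(x,y)\le Ct^{-d/2},\qquad
\int_t^\infty\sum_k\|\nabla_kq_s\|_{\ell^2}^2\,ds\le Ct^{-d/2}.
\end{equation}

\subsection{Cocycles and the relaxed condition}

Let $\cG$ be the Hilbert space of square integrable cocycles of slope zero, with $\|\Theta\|^2=\sum_k\|\Theta(k)\|_2^2$. For a function $g$ let $\nabla g$ be the cocycle $x\mapsto\nabla_xg$. The cocycles $\nabla g$ with $g$ bounded are dense in $\cG$. Indeed, $g=-|B_R|^{-1}\sum_{x\in B_R}\Theta(x)$ satisfies $\nabla_kg=\Theta(k)-\cA_R\Theta(k)$, so it suffices to use the mean ergodic theorem and truncate $g$. The same argument applies to slope zero cocycles in $\cL^1$.

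If $j_k\in\cL^2$ and $j_k=-T_kj_{-k}$, then
\begin{equation}\label{div}
\sum_kj_k=-\tfrac12\sum_k\nabla_{-k}j_k,\qquad\text{hence}\qquad\Big\|\sum_kj_k\Big\|_-\le\sum_k\|j_k\|_2 .
\end{equation}
This applies to $j_k=s_k\Theta(k)$ for every square integrable cocycle $\Theta$. It also applies to $j_k=v_k(g+T_kg)$, $g\in\cL^2$, whose sum is $Ag$.

\begin{lemma}\label{lem:dual}
The walk has harmonic coordinates if and only if \eqref{RH} holds.
\end{lemma}

\begin{proof}
Define the bounded operator $\Lambda:\cG\to\cL^2$ by $\Lambda\Theta=\sum_kp_k\Theta(k)$, and let $b=\sum_kkp_k$. Harmonic coordinates exist if and only if every $b_i$ lies in the range of $\Lambda$. By the Riesz representation theorem this is equivalent to the bound $|\langle b_i,f\rangle|\le C\|\Lambda^*f\|$ for all $f$. Since $\Lambda\nabla g=Lg$ and the $\nabla g$ are dense, $\|\Lambda^*f\|=\|L^*f\|_-$. By \eqref{dirichlet}, $\|f\|_+\le C\|L^*f\|_-$, and by \eqref{div}, $\|Sf\|_-\le C\|f\|_+$. So $\|L^*f\|_-$ is comparable to $\|f\|_++\|Af\|_-$. Finally $b_i-\varphi_i=\sum_ks_kk_i\in\cH_{-1}$ by \eqref{div}.
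\end{proof}

\section{From the heat kernel to harmonic coordinates}\label{s:extract}

\begin{proposition}\label{prop:extract}
If {\rm(S)} fails, then the reversed walk has harmonic coordinates.
\end{proposition}

Failure of \eqref{S} means that at some large times the heat kernel has a bump of diffusive width. On the sides of the bump it should look like a harmonic function with non-zero slope. We do not know where the bump is, or how it moves. We therefore test the gradient of the heat kernel against a smoothed copy of itself, which requires no choice of a centre.

\begin{proof}
The slopes of square integrable cocycles which are harmonic for the reversed walk form a linear subspace of $\R^d$. So it suffices to fix a unit vector $a$ and find such a cocycle whose slope $m$ satisfies $a\cdot m>0$.

\medskip\noindent\emph{Step 1: choice of the environment.}
Let $\cD$ be a countable shift invariant algebra over $\mathbb Q$ of bounded functions, which is dense in $\cL^2$ and contains $1$ and the $p_k$. Almost surely,
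\begin{equation}\label{erg2}
\frac1t\int_t^{2t}\bE_\omega(\cA_{2\sqrt t}f)(\eta(s))\,ds\to\pi(f)\qquad\text{for all }f\in\cD .
\end{equation}
To see this apply \eqref{erg} to $\sup_{R\ge n}|\cA_Rf-\pi(f)|$, whose mean tends to zero as $n\to\infty$ by the spatial ergodic theorem. Fix one $\omega$ for which \eqref{standing} holds along the orbit, \eqref{erg2} holds, and \eqref{S} fails.

For large $t$ put $R=\sqrt t$ and $u(s,x)=R^dq_s(x)$, $s\in[t,2t]$. For functions of $(s,x)$ write
\[
[U]=\frac1{tR^d}\int_t^{2t}\sum_xU(s,x)\,ds .
\]
By \eqref{nash},
\begin{equation}\label{ubounds}
0\le u\le C,\qquad \sum_xu(s,x)=R^d,\qquad \big[|\nabla_yu|^2\big]\le C|y|^2R^{-2}.
\end{equation}
By Cauchy--Schwarz and \eqref{nash}, $\max_xq_{3t}(x)\le CR^{-d/2}\|q_{2t}\|_{\ell^2}$. As $\|q_s\|_{\ell^2}$ is non-increasing, there are $\delta>0$ and a sequence $t\to\infty$ along which $[u^2]\ge\delta$. All limits below are taken along this sequence.

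\medskip\noindent\emph{Step 2: the test function.}
Identify the dual torus of $\Z^d$ with a cube centred at $0$, and let $d\xi$ be normalized Haar measure. The measure
\[
\mu(d\xi)=\frac{R^d}t\int_t^{2t}|\widehat q_s(\xi)|^2\,ds\;d\xi
\]
has mass $[u^2]\ge\delta$ and density at most $R^d$, and $\int|R\xi|^2d\mu\le C$ by \eqref{ubounds}. Hence for a large constant $K$
\begin{equation}\label{mass}
\mu\big\{|R\xi|\le K,\ |Ra\cdot\xi|\ge K^{-d}\big\}\ge\delta-CK^{-2}-CK^{-1}\ge\delta/2 .
\end{equation}
Choose a smooth even function $\rho$, supported in the unit ball, with $\widehat\rho\ge0$ everywhere and $\widehat\rho\ge1$ on $\{|\xi|\le K\}$. The convolution square of a narrow even bump of integral $2$ will do. Let $\rho_R(x)=R^{-d}\rho(x/R)$ for $x\in\Z^d$. By Poisson summation $\widehat{\rho_R}(\xi)\ge\widehat\rho(R\xi)$. Define
\[
D=R\sum_{i=1}^da_i\nabla_{e_i},\qquad\kappa=D\rho_R,\qquad\zeta=\kappa*u .
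\]
The symbol of $D$ has modulus $|Ra\cdot\xi|+O(R|\xi|^2)$. Parseval's identity and \eqref{mass} give
\begin{equation}\label{positive}
\varliminf\,[\zeta\,Du]=\varliminf\int\widehat{\rho_R}\,|\widehat D|^2\,d\mu\ge\tfrac12\delta K^{-2d}.
\end{equation}

The discrete derivatives of $\kappa$ of order $j\le2$ are $O(R^{-d-j})$ and are supported in $B_{2R}$. Also
\[
\partial_s\zeta(s,x)=\sum_yu(s,y)\sum_kp_k(\tau_y\omega)\,(\nabla_{-k}\kappa)(x-y).
\]
Let $\bar u(s,x)$ be the average of $u(s,\cdot)$ over $x+B_{2R}$. It follows that
\begin{equation}\label{zbounds}
|\zeta|+R|\nabla_k\zeta|+R|\partial_s\zeta|+R^2|\nabla_k\partial_s\zeta|\le C\bar u,\qquad \bar u\le C,\qquad[\bar u]=1 .
\end{equation}

\medskip\noindent\emph{Step 3: the cocycle.}
For $f\in\cD$ and $y\in\Z^d$ put $F(x)=f(\tau_x\omega)$ and
\[
\ell_t(y,f)=R\,[F\,\zeta\,\nabla_yu].
\]
By \eqref{ubounds} and \eqref{zbounds}, $|\ell_t(y,f)|^2\le C|y|^2[F^2\bar u]$, and $[F^2\bar u]\to\pi(f^2)$ by \eqref{erg2}. Pass to a subsequence along which all the $\ell_t(y,f)$ converge. For each $y$ the limit extends to a bounded linear functional on $\cL^2$. So there are $\Theta(y)\in\cL^2$ with
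\[
\lim\ell_t(y,f)=\langle\Theta(y),f\rangle,\qquad f\in\cD .
\]
Write $\nabla_{y+z}u=\nabla_yu+(\nabla_zu)(\cdot+y)$ and shift the summation variable in the second term. This gives
\[
\big|\ell_t(y+z,f)-\ell_t(y,f)-\ell_t(z,T_{-y}f)\big|\le CR\,\big[|\nabla_{-y}\zeta|\,|\nabla_zu|\big]=O(R^{-1}).
\]
Thus $\Theta$ is a cocycle. Its slope $m$ satisfies $a\cdot m=\lim[\zeta\,Du]>0$, by \eqref{positive}.

\medskip\noindent\emph{Step 4: harmonicity.}
We use $L^*_\omega u=\partial_su$ and integrate by parts in time. The boundary terms are $O(R/t)$, so
\[
\sum_k\ell_t(k,p_k^*f)=R\,[F\zeta\,\partial_su]=-R\,[F\,u\,\partial_s\zeta]+O(R^{-1}).
\]
Take $f=\nabla_lg$ with $g\in\cD$ and $l\in\cE$, and sum by parts in space. By \eqref{ubounds} and \eqref{zbounds},
\[
\big|[F\,u\,\partial_s\zeta]\big|\le C\big[|\nabla_{-l}u|^2\big]^{1/2}\big[|\partial_s\zeta|^2\big]^{1/2}+C\big[u\,|\nabla_{-l}\partial_s\zeta|\big]=O(R^{-2}).
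\]
Therefore $\sum_kp_k^*\Theta(k)$ is orthogonal to all $\nabla_lg$. By ergodicity it is constant, and it remains to see that its mean is zero. The mean of $\sum_kp_k^*\Theta(k)$ vanishes when $\Theta=\nabla g$, hence for all $\Theta\in\cG$. It also vanishes when $\Theta(x)=m\cdot x$, since $\pi(s_k)=\pi(s_{-k})$ and $\pi(v_k)=0$. Our cocycle is a sum of these two types.
\end{proof}

\section{The local limit theorem and proof of Theorem \ref{thm:main}}\label{s:llt}

The corrector is usually controlled by combining its sublinearity on average with a bound on the displacement. No such bound is available here. We use instead that the walk both starts and ends at typical sites of the environment.

\begin{lemma}\label{lem:two}
Let $\chi$ be an integrable cocycle of slope zero.

\smallskip\noindent
(i) Almost surely $R^{-d-1}\sum_{x\in B_R}|\chi(x)|\to0$.

\smallskip\noindent
(ii) For each $\eps>0$ there are sets $\Omega_{\eps,n}$, increasing in $n$, with $\pi(\Omega_{\eps,n})\to1$, such that
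\[
|\chi(\omega,x)|\le\eps(|x|+n)\qquad\text{whenever }\omega\in\Omega_{\eps,n}\text{ and }\tau_x\omega\in\Omega_{\eps,n}.
\]
\end{lemma}

\begin{proof}
Part (i) is known (cf.\ \cite{T18}), but the proof is short. Let $a=\sum_k|\chi(k)|$. Join $0$ to each $x\in B_R$ by a monotone lattice path at bounded distance from the segment. At most $CR^d(1+|z|)^{1-d}$ of these paths visit a site $z$. Summing over dyadic shells gives
\[
\sum_{x\in B_R}|\chi(x)|\le CR^{d+1}\sup_{r\ge0}\cA_ra .
\]
Subtracting $\nabla g$, with $g$ bounded, does not change the upper limit in (i) and makes $\|a\|_1$ arbitrarily small. Wiener's maximal inequality finishes the proof.

For (ii) let $\Omega_{\eps,n}$ be the set on which $|B_R|^{-1}\sum_{z\in B_{2R}}|\chi(z)|\le\eps R/2$ for all integers $R\ge n$. Take $R=|x|_\infty+n$ and average the identity $\chi(\omega,x)=\chi(\omega,z)-\chi(\tau_x\omega,z-x)$ over $z\in B_R$.
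\end{proof}

\begin{proposition}\label{prop:llt}
If the walk has harmonic coordinates, then {\rm(G)} holds.
\end{proposition}

\begin{proof}
Let $\Psi(x)=x+\chi(x)$ be a vector of square integrable harmonic cocycles with slopes $e_1,\dots,e_d$. For almost every $\omega$, $M(t)=\Psi(\omega,X(t))$ is a square integrable martingale under $\bP_\omega$. The ergodic theorem for $\eta$ gives convergence of its normalized bracket, and the Lindeberg condition. By the martingale invariance principle \cite{Hel}, $T^{-1/2}M(T\,\cdot)$ converges under $\bP_\omega$ to a Brownian motion with covariance $\sigma^2$, where
\[
a\cdot\sigma^2a=\sum_k\pi\big(p_k(a\cdot\Psi(k))^2\big)=\sum_k\pi\big(s_k(a\cdot\Psi(k))^2\big)\ge s_*\sum_k(a\cdot k)^2=2s_*|a|^2 .
\]
From now on $\omega$ is a fixed typical environment.

\medskip\noindent\emph{Step 1: the corrector at most times.}
Let $\beta(s)=\bE_\omega\big(1\wedge s^{-1/2}|\chi(X(s))|\big)$. Take a rational $\eps\le\frac12$, and $n$ so large that $\omega\in\Omega_{\eps,n}$. If $\eta(s)\in\Omega_{\eps,n}$, then Lemma \ref{lem:two}(ii) and $X=M-\chi(X)$ give
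\begin{equation}\label{absorb}
|\chi(X(s))|\le2\eps(|M(s)|+n).
\end{equation}
By \eqref{erg} and the central limit theorem for $M$, the upper limit of $t^{-1}\int_t^{2t}\beta$ is at most $1-\pi(\Omega_{\eps,n})+C\eps$. Hence
\begin{equation}\label{beta}
\frac1t\int_t^{2t}\beta(s)\,ds\to0 .
\end{equation}

\medskip\noindent\emph{Step 2: the local limit theorem at most times.}
Fix $\eps\in(0,\frac14)$ and call $s$ \emph{bad} if $\|q_s-\gamma_s\|_{\ell^1}>\eps$. We claim that the bad times in $[t,2t]$ have measure $o(t)$. If not, \eqref{nash}, \eqref{beta} and Markov's inequality provide a sequence of bad times $s\to\infty$ along which
\[
\beta(s)\to0,\qquad\sum_k\|\nabla_kq_s\|_{\ell^2}^2\le Cs^{-d/2-1}.
\]
Along this sequence $s^{-1/2}X(s)\Rightarrow\mathcal N(0,\sigma^2)$. Partition $\Z^d$ into cubes of side $\lceil\delta\sqrt s\rceil$, and let $\Pi$ replace a function by its average on each cube. Poincar\'e's inequality gives $\|q_s-\Pi q_s\|_{\ell^2}\le C\delta s^{-d/4}$, and the same bound holds for $\gamma_s$. By weak convergence $\Pi q_s-\Pi\gamma_s\to0$ in $\ell^1(B_{K\sqrt s})$. Therefore
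\[
\varlimsup\|q_s-\gamma_s\|_{\ell^1}\le C\delta K^{d/2}+2\int_{|y|_\infty>K}\gamma_1(y)\,dy .
\]
Taking $K$ large and then $\delta$ small gives a contradiction.

\medskip\noindent\emph{Step 3: all times.}
Let $t$ be large. By Step 2, for most pairs $a,b\in[0,\eps t]$ none of $t-a$, $t-b$, $t-a-b$ is bad. Fix such a pair. On $[(1-2\eps)t,t]$ the densities $\gamma_s$ are within $C\eps$ of each other in $\ell^1$. Evolution for time $a$ contracts $\ell^1$, so
\[
\|q_t-q_{t-b}\|_{\ell^1}\le\|q_{t-a}-q_{t-a-b}\|_{\ell^1}\le C\eps .
\]
As $t-b$ is not bad, $\|q_t-\gamma_t\|_{\ell^1}\le C\eps$. This proves \eqref{LLT}. Together with Lemma \ref{lem:two}(i) it shows that $t^{-1/2}\chi(X(t))\to0$ in $\bP_\omega$-probability. Convergence of the finite dimensional distributions follows.

\medskip\noindent\emph{Step 4: the plane.}
For $d=2$ we show, in the manner of \cite{BB}, that almost surely
\begin{equation}\label{unif}
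\max_{x\in B_R}|\chi(x)|=o(R).
\end{equation}
Write $\chi=\chi'+\nabla g$, where $g$ is bounded and $a=\sum_k|\chi'(k)|$ has mean at most $\eps^2$. For large $R$ we have $\sum_{z\in B_{2R}}T_za\le20\eps^2R^2$. Call a row or column of $B_{2R}$ good if the sum of $T_za$ along it is at most $40\eps R$. At most $\eps R/2$ rows, and as many columns, are not good. So each point of $B_R$ lies in a rectangle with sides at most $2\eps R$ bounded by good lines. On the union of the good lines $\chi'$ oscillates by at most $120\eps R$. The walk leaves finite sets, by \eqref{nash}, so the components of $\Psi$ obey the maximum principle in each rectangle. Hence $\chi$ oscillates on $B_R$ by at most $C\eps R+C\|g\|_\infty$, which proves \eqref{unif}.

By \eqref{unif}, $|\chi(X(s))|\le\eps|M(s)|+C(\eps,\omega)$ for all $s$. So the invariance principle passes from $M$ to $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
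Clearly \eqref{LLT} excludes \eqref{S}. Suppose that (S) fails. By Propositions \ref{prop:extract} and \ref{prop:llt} the reversed walk satisfies (G), so it does not satisfy (S). Proposition \ref{prop:extract}, applied to the reversed walk, gives harmonic coordinates for the original walk. These imply (G) by Proposition \ref{prop:llt}. Thus failure of (S), existence of harmonic coordinates and (G) are equivalent. Lemma \ref{lem:dual} adds \eqref{RH} to the list.
\end{proof}

In case (S) we have $\bP(|X(t)|\le K\sqrt t)\to0$ by bounded convergence. This proves Corollary \ref{cor}.

\section{The P\'eclet number and proof of Theorem \ref{thm:necessary}}\label{s:peclet}

The map $N_\lambda$ of \eqref{Pe} is pointwise subadditive. We have
\begin{equation}\label{N2}
\langle g,G_\lambda g\rangle\le\|N_\lambda g\|_2^2\le2\langle g,G_\lambda g\rangle,\qquad
\langle g,G_\lambda g\rangle\uparrow2\|g\|_-^2\quad\text{as }\lambda\downarrow0 .
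\end{equation}
We also need a weak type bound, uniform in $\lambda$: for $F_0,F_k\in\cL^1$ and $a>0$,
\begin{equation}\label{weak}
\pi\Big\{N_\lambda\Big(\sqrt\lambda F_0+\sum_k\nabla_kF_k\Big)>a\Big\}\le\frac Ca\Big(\|F_0\|_1+\sum_k\|F_k\|_1\Big).
\end{equation}
Indeed, $\lambda G_\lambda$ is a contraction of $\cL^1$. The operators $\sqrt\lambda\nabla_lG_\lambda$ are uniformly bounded on $\cL^1$, because the gradient of the heat kernel of simple random walk has $\ell^1$-norm $O(t^{-1/2})$. The Fourier multiplier of $\nabla_l\nabla_kG_\lambda$ has derivatives of each order $j\ge0$ bounded by $C_j|\xi|^{-j}$, uniformly in $\lambda$. Its summable kernel $K_\lambda$ therefore satisfies $|\nabla K_\lambda(x)|\le C(1+|x|)^{-d-1}$. The Calder\'on--Zygmund theorem \cite[Chapters I and VI]{Stein} states that a convolution with a bounded multiplier and such a kernel is of weak type $(1,1)$ on $\Z^d$, with a constant depending only on these bounds. Calder\'on's transference principle \cite{Cal} carries this inequality over to $\Omega$.

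\begin{proof}[Proof of Theorem \ref{thm:necessary}]
Assume that (G) holds and \eqref{H} fails. Since $\varphi_i=2v_{e_i}+\nabla_{-e_i}v_{e_i}$, some $v_k$ is not in $\cH_{-1}$. By \eqref{N2}, $\|\Pe_\lambda\|_2\to\infty$.

We first decompose the flow. Put $w_k=G_\lambda v_k$ and $h_{k,l}=\nabla_kw_l-\nabla_lw_k$. From $w_k=-T_kw_{-k}$ and $\sum_kw_k=0$ we get
\[
h_{k,l}=-h_{l,k}=-T_kh_{-k,l},\qquad v_k=\lambda w_k+\sum_lh_{k,l}.
\]
For $\Theta\in\cG$ let $Z_{k,l}=h_{k,l}\,(\Theta(k)-\Theta(l))$. The symmetries of $h$ and the cocycle identity give $Z_{-k,-l}=-T_{-k-l}Z_{k,l}$. Hence
\[
\sum_kv_k\Theta(k)=\lambda\sum_kw_k\Theta(k)+\frac12\sum_{k,l}Z_{k,l}
=\lambda\sum_kw_k\Theta(k)-\frac14\sum_{k,l}\nabla_{-k-l}Z_{k,l}.
\]
Both $\sqrt\lambda|w_k|$ and $|h_{k,l}|$ are at most $\Pe_\lambda$, and $\nabla_{-k-l}=\nabla_{-k}+\nabla_{-l}T_{-k}$. So \eqref{weak} and Cauchy--Schwarz yield
\begin{equation}\label{small}
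\pi\Big\{N_\lambda\Big(\sum_kv_k\Theta(k)\Big)>a\|\Pe_\lambda\|_2\Big\}\le\frac Ca\|\Theta\| .
\end{equation}

Now write the $i$-th harmonic coordinate as $\Psi_i(x)=x_i+\nabla_xg+\Theta(x)$, with $g$ bounded and $\|\Theta\|\le\eps$. The equation $\sum_k(s_k+v_k)\Psi_i(k)=0$ becomes
\[
-2v_{e_i}=r+\sum_kv_k\Theta(k),\qquad r=\nabla_{-e_i}v_{e_i}+Ag+\sum_ks_k\Psi_i(k).
\]
By \eqref{div}, $r\in\cH_{-1}$. So $\|N_\lambda r\|_2$ stays bounded, and \eqref{small} gives
\[
\varlimsup_{\lambda\to0}\pi\big\{N_\lambda v_{e_i}>a\|\Pe_\lambda\|_2\big\}\le C\eps/a .
\]
Here $\eps$ is arbitrary, and $N_\lambda v_{-e_i}$ is a translate of $N_\lambda v_{e_i}$. Thus $\Pe_\lambda/\|\Pe_\lambda\|_2\to0$ in probability.

Being bounded in $\cL^2$, this ratio then tends to zero in $\cL^1$. But \eqref{revH} extends by continuity to $w_k$ and $\nabla_lw_k$, and gives $\|\Pe_\lambda\|_2\le C\|\Pe_\lambda\|_1$. So under \eqref{revH}, (G) implies \eqref{H}. The converse always holds, since \eqref{H} implies \eqref{RH}.
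\end{proof}

\section{The stream function and proof of Theorem \ref{thm:plane}}\label{s:plane}

In this section $d=2$ and (G) holds. By Theorem \ref{thm:main} and Proposition \ref{prop:extract}, the walk and the reversed walk have harmonic coordinates $\Psi$ and $\Psi^*$. By \eqref{unif}, both equal $x+o(|x|)$. Cut each face along the diagonal parallel to $e_1+e_2$, and extend $\Psi$ affinely to the triangles. Define
\[
J=\int_{Q_0}\det D\Psi\ \in\cL^1 .
\]
We will transport $H$ by $\Psi$ and identify the result as the curl of a monotone vector field.

\begin{lemma}\label{lem:jac}
Almost surely $\det D\Psi\ge0$, and the sets $\Psi(Q_x)$ tile $\R^2$ up to null sets. Their areas are $T_xJ$, and $\pi(J)=1$.
\end{lemma}

\begin{proof}
We use Floater's form of Tutte's theorem \cite[Theorem 4.1]{Flo}. It says that a piecewise affine map of a triangulated polygon is injective under three conditions: the boundary is mapped homeomorphically onto the boundary of a convex region; no interior edge with both ends on the boundary is mapped into the boundary; and each interior vertex is mapped to a convex combination, with positive weights, of the images of all its neighbours.

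For integer $R$ let $\Psi_R$ be $L_\omega$-harmonic at the interior sites of $B_R$, and equal to the identity on the boundary. Add $\eps>0$ to the weights of all six neighbours of each interior vertex. The perturbed solution is injective, and it preserves orientation because it fixes the boundary. The unperturbed Dirichlet problem is uniquely solvable, so letting $\eps\to0$ gives $\det D\Psi_R\ge0$.

Put $w=\Psi_R-\Psi$. By the maximum principle $\max_{B_R}|w|=o(R)$. Let $\zeta_0\ge0$ be smooth, equal to $1$ on $[-\frac23,\frac23]^2$ and supported in $[-\frac34,\frac34]^2$, and let $\zeta=\zeta_0(\Psi^*/R)$. For large $R$, $\zeta=1$ on $B_{R/2+2}$ and $\zeta=0$ outside $B_{R-2}$. Since $L_\omega^*\Psi^*=0$, Taylor's formula gives $|L^*_\omega\zeta|\le CR^{-2}\sum_k|\nabla_k\Psi^*|^2$. By the ergodic theorem,
\[
\sum_x\zeta(x)\sum_kp_k(\tau_x\omega)|\nabla_kw(x)|^2=\sum_x\zeta\,L_\omega|w|^2=\sum_x|w|^2L^*_\omega\zeta=o(R^2).
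\]
The two rates on any edge add up to at least $2s_*$. So on $[-R/2,R/2]^2$ we have $\int|Dw|^2=o(R^2)$, while $\int|D\Psi|^2=O(R^2)$. On this square, therefore,
\[
\int(\det D\Psi)_-\le\int|\det D\Psi-\det D\Psi_R|=o(R^2).
\]
The ergodic theorem now gives $\det D\Psi\ge0$.

The map $\Psi$ is proper and has degree one. Hence almost every point has exactly one preimage. It follows that $\sum_{x\in B_R}T_xJ=(1+o(1))|B_R|$, so $\pi(J)=1$.
\end{proof}

Let $U_R$ denote the disc of radius $R$ about the origin.

\begin{lemma}\label{lem:mono}
Let $w:\R^2\to\R^2$ be smooth, with $Dw+Dw^T\ge0$, and put $\theta=\frac12(\partial_2w_1-\partial_1w_2)$. Then
\[
\min_{c\in\R}\int_{U_R}(\theta-c)^2\le CR^{-2}\Big(\int_{U_{2R}}\dv w\Big)^2 .
\]
\end{lemma}

\begin{proof}
By scaling take $R=1$, and let $m=\int_{U_2}\dv w$. The Poincar\'e--Korn inequality in $L^1$ \cite[Chapter II]{Tem} states that, after subtracting an affine map with skew-symmetric derivative, $\int_{U_2}|w|\le C\int_{U_2}|Dw+Dw^T|$. The subtraction changes $\theta$ by a constant, and the right side is at most $Cm$.

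The field $w$ is monotone, so $w(y)\cdot z\le w(y+z)\cdot z$. For $y\in U_1$ integrate this over $\{z\in U_1:w(y)\cdot z>0\}$, to get $|w(y)|\le Cm$. The map $w+\eps\,\mathrm{id}$ is injective. Its Jacobian is $\theta^2$ plus the determinant of a positive definite matrix. Thus $\int_{U_1}\theta^2$ is at most the area of the image of $U_1$, which is at most $C(m+\eps)^2$. Let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Fix a typical $\omega$ and let $\widetilde H=H(x)$ on $\Psi(Q_x)$. Let $\alpha$ be a smooth, compactly supported vector field. Write $z_{x,k}=\Psi(x+k)-\Psi(x)$, and let $I_{x,k}$ be the line integral of $\alpha$ along the segment from $\Psi(x)$ to $\Psi(x+k)$. By Green's theorem on each image triangle, and since $I_{x,k}=-I_{x+k,-k}$,
\[
\int\widetilde H\,(\partial_1\alpha_2-\partial_2\alpha_1)=\frac12\sum_{x,k}v_k(\tau_x\omega)I_{x,k}=\frac12\sum_{x,k}p_k(\tau_x\omega)I_{x,k}.
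\]
By Taylor's formula,
\[
I_{x,k}=\alpha(\Psi(x))\cdot z_{x,k}+\int_0^1(1-r)\,z_{x,k}\cdot D\alpha(\Psi(x)+rz_{x,k})\,z_{x,k}\,dr .
\]
The first term disappears from the sum because $\Psi$ is harmonic. We obtain
\[
\int\widetilde H\,(\partial_1\alpha_2-\partial_2\alpha_1)=\sum_{i,j}\int\partial_j\alpha_i\,d\Sigma_{ij},
\]
where
\[
\Sigma=\frac12\sum_{x,k}p_k(\tau_x\omega)\,z_{x,k}z_{x,k}^T\int_0^1(1-r)\,\delta_{\Psi(x)+rz_{x,k}}\,dr .
\]
The matrix valued measure $\Sigma$ is positive semidefinite. By \eqref{unif} and the ergodic theorem, $\operatorname{tr}\Sigma(U_R)\le CR^2$ for large $R$, with a deterministic $C$. The identity above says that both rows of
\[
\begin{pmatrix}\Sigma_{22}&\widetilde H-\Sigma_{12}\\-\widetilde H-\Sigma_{12}&\Sigma_{11}\end{pmatrix}
\]
are curl-free distributions. After mollification this matrix is $Dw$ for a field $w$ as in Lemma \ref{lem:mono}. Removing the mollification gives $\min_c\int_{U_R}(\widetilde H-c)^2\le CR^2$ for large $R$. By Lemma \ref{lem:jac} there are, for all large $R$, numbers $c_R(\omega)$ such that
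\begin{equation}\label{osc}
\sum_{x\in B_R}J(\tau_x\omega)\,(H(\omega,x)-c_R)^2\le C|B_R| .
\end{equation}

Let $2\delta=\pi\{J\ge1\}$, which is positive. By \eqref{osc} there is a deterministic $K$ such that, for large $R$, at least $\delta|B_R|$ sites of $B_R$ satisfy $|H(x)-c_R|\le K$. Now let $\Z^d$ act on $\Omega\times\R$ by $(\omega,a)\mapsto(\tau_x\omega,a+H(\omega,x))$. This action preserves $d\pi\,da$. Let $F_R$ be the average over $B_R$ of the translates of $\mathbf 1_{\{|a|\le K+1\}}$. For large $R$, $F_R(\omega,a)\ge\delta$ whenever $|a+c_R|\le1$. By Fatou's lemma and the mean ergodic theorem, $F_R$ converges in $L^2(d\pi\,da)$ to a non-zero invariant function $F$.

The measures $F(\omega,a)^2\,da$ have finite total mass, which is a positive constant by ergodicity. The measure belonging to $\tau_x\omega$ is that belonging to $\omega$, shifted by $H(\omega,x)$. So the smallest median $h(\omega)$ of this measure satisfies $T_xh-h=H(x)$.

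Finally, \eqref{osc} reads $\cA_R\big(J(h-c)^2\big)(\omega)\le C$ with $c=c_R+h(\omega)$. These numbers $c$ stay bounded as $R\to\infty$: a fraction $\delta$ of the values $h(\tau_x\omega)$, $x\in B_R$, lie within $K$ of $c$, and the empirical laws of these values are tight. Hence $\cA_R(Jh^2)$ stays bounded, and $\pi(Jh^2)<\infty$.
\end{proof}

\section{Large eddies and proof of Theorem \ref{thm:eddies}}\label{s:eddies}

A fast eddy acts like a perfect conductor. Its contribution to \eqref{RH} is bounded in terms of its shape, however large its stream tensor may be. We superpose sparse eddies of all sizes.

\subsection{The environment}

A \emph{pattern} $(Q,b,\zeta)$ consists of a box $Q\subset\R^d$, centred at $0$ and with rational sides; a smooth divergence-free field $b\not\equiv0$ with $|b|\le\frac12$; and a smooth function $\zeta$, compactly supported in the interior of $Q$, which equals $1$ near $\supp b$. Its \emph{cost} is
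\[
\frac1{|Q|}\Big(|\supp\zeta|+\int|D(y\zeta(y))|^2\,dy\Big).
\]
Enlarging $Q$ makes the cost as small as we like. Take patterns $(Q_n,b_n,\zeta_n)$, $n\ge1$, of cost less than $2^{-n}$. We choose integers $N_n$ successively, each as large as is required below. We also require that the sides of $N_nQ_n$ generate a lattice $\Gamma_n\subset\Gamma_{n-1}$, where $\Gamma_0=\Z^d$. Let $\Omega$ be the inverse limit of the groups $\Z^d/\Gamma_n$, with Haar measure $\pi$. A point $\omega$ is a nested sequence of cosets $\omega_n$, and $\tau_x\omega=(\omega_n-x)_n$. This action is ergodic.

Each $z\in\omega_n$ is the centre of an \emph{eddy of level $n$}, with \emph{region} $z+N_n\supp\zeta_n$. Its flow along the edge $(x,x+k)$ is the flux of $b_n((\cdot-z)/N_n)$ through the corresponding face of the unit cube centred at $x$. This flow is divergence-free. For $N_n$ large, $\zeta_n((\cdot-z)/N_n)=1$ at both ends of every edge which carries it. Erase each eddy whose region meets the region of an eddy of higher level, erased or not. The surviving regions are disjoint. Let $v$ be the sum of the surviving flows, and let $p_k=1+v_k$.

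Let $E_n$ be the event that no region of level greater than $n$ comes within distance $N_n^3$ of $0$. For $N_m$ large, the probability that a region of level $m$ comes within $N_{m-1}^3$ of $0$ is less than $2^{-m}$. So $\pi(E_n^c)\le2^{-n}$. If an eddy of level $n$ is erased, then $E_n$ fails as seen from every site of its cell $z+N_nQ_n$. So the surviving proportion of the eddies of each level is at least $\frac12$.

Define $f_n(\omega)=-\sum_zz\,\zeta_n(-z/N_n)$, summed over the surviving centres of level $n$. Then $f_n$ is bounded, and $\|f_n\|_+^2\le C2^{-n}$ for $N_n$ large, by the bound on the cost. Wherever $v_k\ne0$ we have $\sum_n\nabla_kf_n=k$. Therefore $\varphi=\sum_nAf_n$ in $\cL^2$. This shows that $\pi(v_k)=0$, and that
\[
|\langle\varphi,f\rangle|\le\sum_n\|f_n\|_+\,\|Af\|_- .
\]
Thus \eqref{RH} holds, and so does (G).

In a surviving eddy of level $n$, for $y$ near $\supp b_n$, the drift at the site $z+N_ny$ is $2b_n(y)+O(1/N_n)$. Doob's and Gronwall's inequalities give the usual \emph{fluid limit}. If the walk starts in $z+N_n\supp b_n$, then on any fixed time interval $N_n^{-1}(X(N_nt)-z)$ stays close to the solution of $\dot y=2b_n(y)$, with probability tending to $1$ as $N_n\to\infty$. This is uniform in the starting point and in the other levels.

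\begin{proof}[Proof of Theorem \ref{thm:eddies}(i)]
Since $b_n\not\equiv0$, there is a time $t_n$ at which its flow has moved all points of some ball by a definite distance. The probability that the origin lies in the corresponding part of a surviving eddy is bounded below independently of $N_n$. Hence $\bE|X(N_nt_n)|^2\ge c_nN_n^2$, where $c_n>0$ depends only on the pattern. Choose $N_n$ so that $\eps(N_nt_n)\le c_n/(nt_n^2)$.
\end{proof}

\subsection{Eddies with long thin tails}

Part (i) holds for any patterns of small cost. For (ii) we choose them so that they collect the walk in small balls and send it on a long, quick excursion.

\begin{proof}[Proof of Theorem \ref{thm:eddies}(ii)]
Let $d\ge3$ and write $y=(y_1,y')$. Start from the rotation field $b^0(y)=\beta(y)(-y_2,y_1-1,0,\dots,0)$. Here $\beta$ is a smooth function of the distance to the unit circle with centre $e_1$ in the $(y_1,y_2)$-plane. It equals $1$ up to distance $\frac14$ and $0$ beyond distance $\frac12$. For a small rational $r$ and $0<\delta<r$ consider the diffeomorphism $F(y)=(\alpha(y_1),\varrho(y_1)y')$. The increasing diffeomorphism $\alpha$ of $\R$ satisfies $\alpha(y_1)=ry_1$ for $y_1\le\frac12$, $\alpha(1)=2$ and $\alpha(\frac52)=3$. The smooth function $\varrho$ has values in $[\delta,r]$, and equals $r$ for $y_1\le\frac14$ and $\delta$ for $y_1\ge\frac12$.

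Let $b$ be a small positive multiple of $(DF\,b^0/\det DF)\circ F^{-1}$. This field is divergence-free, and its streamlines are the images of those of $b^0$. It is supported in
\[
\{|y|\le2r\}\cup\big([0,3]\times\{|y'|\le2\delta\}\big).
\]
Every trajectory which starts in $\{|y|\le r/4\}$ reaches $\{y_1\ge2\}$ within a time depending only on $b$.

As $d\ge3$, the segment $[0,3]e_1$ has capacity zero. So there is a smooth $\zeta'$ with values in $[0,1]$, equal to $1$ near the segment and supported within distance $r$ of it, such that $|\supp\zeta'|+\int|D\zeta'|^2\le r^d$. Choose $\delta$ so that $\zeta'=1$ near the tube above. Let $\zeta''$ be a standard cutoff between the balls of radii $3r$ and $4r$, and let
\[
\zeta=1-(1-\zeta')(1-\zeta''),\qquad Q=[-5,5]\times[-5r,5r]^{d-1}.
\]
This pattern has cost $O(r)$. We use such patterns at all levels.

Fix a level $n$ and write $N=N_n$, $r=r_n$. Let $U$ be the set of environments in which some point of $\omega_n$ lies within $rN/4$ of $0$. Let $\vartheta$ be the time at which $\eta$ hits $U$, and put $u=\bE_\omega\exp(-\vartheta/N^2)$. Then $u=1$ on $U$ and $Lu=N^{-2}u$ off $U$. So $\langle1-u,(N^{-2}-L)u\rangle=0$, and \eqref{dirichlet} gives
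\begin{equation}\label{cap}
\|u\|_+^2\le2N^{-2}\pi(u).
\end{equation}
In each cell of level $n$, the function $w(x)=1-u(\tau_x\omega)$ vanishes on a fixed fraction of the central cube of side $10rN$. Poincar\'e's inequality in this cube, and summation along lines parallel to $e_1$, give
\[
\sum_{\rm cube}w^2\le Cr^2N^2\sum_{\rm cube}|\nabla w|^2,\qquad
\sum_{\rm cell}w^2\le\frac Cr\sum_{\rm cube}w^2+CN^2\sum_{\rm cell}|\nabla w|^2,
\]
with $C$ depending only on $d$. Averaging and using \eqref{cap}, we find
\[
(1-\pi(u))^2\le\|1-u\|_2^2\le CN^2\|u\|_+^2\le C\pi(u).
\]
So $\pi(u)$ is bounded below, and there are $c,K>0$, independent of $n$, with $\bP(\vartheta\le KN^2)\ge c$.

With probability tending to $1$ as $n\to\infty$, the event $E_n$ occurs and the walk makes fewer than $N^3/2$ jumps by time $KN^2$. In that case an eddy reached by this time is a surviving one. Apply the strong Markov property at $\vartheta$, and the fluid limit. For $n$ and $N_n$ large, with probability at least $c/2$ the path $N^{-1}X(N^2\,\cdot)$ moves by at least $1$ during a subinterval of $[0,K+1]$ of length $1/n$. So these paths do not converge in law to Brownian motion. Since their finite dimensional distributions do converge, they are not tight.
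\end{proof}

\section{Historical remarks}\label{s:history}

\noindent(1) \emph{Sufficient conditions.}
For diffusions with a square integrable stream tensor, homogenization is due to Oelschl\"ager \cite{Oel}; see also Avellaneda and Majda \cite{AM} and Fannjiang and Papanicolaou \cite{FP96}. The condition was known to be sharp in the sense that shear flows which violate it are superdiffusive. The lattice history up to \cite{KT} is told in \cite[Chapter 3]{KLO}. Quenched theorems under moment conditions are proved in \cite{T18} and by Deuschel, Slowik and Weng \cite{DSW}. T\'oth \cite{T26} replaces ellipticity by integrability of $s_k$ and $1/s_k$, under a weighted form of \eqref{H}. All these results start from an integrability assumption on a stream tensor or a cycle decomposition.

\medskip\noindent(2) \emph{Superdiffusion.}
For Gaussian flows see \cite{KO,TV,CHT,CMOW}. Armstrong, Bou-Rabee and Kuusi \cite{ABK,ABK2} treat flows built from independent scales, and prove a superdiffusive invariance principle in the critical case. For the Manhattan lattice see Ledger, T\'oth and Valk\'o \cite{LTV} and Nguyen \cite{Ng}. These works use the special structure of their models and give rates. Theorems \ref{thm:necessary} and \ref{thm:plane} need no such structure, but give no rate.

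\medskip\noindent(3) \emph{Sources for Theorem \ref{thm:main}.}
Harmonic coordinates are classical \cite{Koz}, and their use together with Nash's bound follows \cite{KT,T18}. The norm in \eqref{RH} is that of the variational formulas for non-reversible diffusivities \cite{FP96,LQSY}, taken at resolvent parameter zero. The weak limit in Section \ref{s:extract} is related to stochastic two-scale convergence \cite{ZP}. Lemma \ref{lem:two}(ii) is an ergodic form of the two-point inequality for Sobolev functions \cite{Haj}. Crippa and De Lellis \cite{CDL} used that inequality along measure preserving flows.

\medskip\noindent(4) \emph{Sources for Theorems \ref{thm:plane} and \ref{thm:eddies}.}
For uniformly elliptic equations in the plane, positivity of the Jacobian is due to Alessandrini and Nesi \cite{AN}. Lemma \ref{lem:mono} belongs to the theory of monotone maps \cite{AA}, and is close to Serre's compensated integrability \cite{Ser}. The passage from bounded oscillations to a coboundary is a variant of an argument of Moore and Schmidt \cite{MS}. That fast flows force harmonic functions to be nearly constant along streamlines is well known in periodic homogenization \cite{FP94}.

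\section{Examples}\label{s:examples}

\noindent(1) \emph{The six-vertex model.}
Orient the edges of $\Z^2$ so that two arrows enter each site. Let $v_k=\pm1$ be the orientation of the edge $(0,k)$ and let $p_k=1+v_k$, so that the walk follows the arrows. Let $\pi$ be any ergodic Gibbs measure of the uniform model with $\pi(v_k)=0$. \emph{Then {\rm(S)} holds.} This is the superdiffusivity left open in \cite{ICM}.

Suppose not, and take $h$ from Theorem \ref{thm:plane}. Its fractional part is invariant, so we may assume that $h$ is integer valued. Then $x\mapsto h(\tau_x\omega)$ is a stationary random graph homomorphism from $\Z^2$ to $\Z$. Outside any finite box the arrows determine the heights up to an additive constant. The constant is determined too, because the empirical law of the heights converges to the law of $h$. So conditioning on the heights outside the box is the same as conditioning on the arrows there, and the height field is a Gibbs measure for uniform homomorphisms. Conditioning on $h$ being even gives a Gibbs measure which is invariant under even translations and has even heights on even sites. Chandgotia, Peled, Sheffield and Tassy \cite{CPST} proved that there is no such measure.

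\medskip\noindent(2) \emph{Randomly oriented Manhattan lattice.}
Give each axis-parallel line of $\Z^d$ an independent fair orientation, and define $v_k$ and $p_k$ as above. Condition \eqref{revH} is Khintchine's inequality, and \eqref{H} fails exactly when $d\le3$, see \cite{KT}. So (S) holds for $d=2,3$, and the local limit theorem \eqref{LLT} holds for $d\ge4$. The superdiffusive lower bounds of \cite{LTV,Ng} concern the Laplace transform of the annealed variance. As Theorem \ref{thm:eddies} shows, a large variance need not reflect the typical displacement.

\medskip\noindent(3) \emph{Stationary stream function which is not square integrable.}
This case is raised in \cite[Section 5]{KT}. Both alternatives occur in it. The planar environment of Theorem \ref{thm:eddies}, with $\eps(t)=1/t$, satisfies (G) but not \eqref{H}, and its stream function is stationary by Theorem \ref{thm:plane}. On the other hand, let $(h_n)_{n\in\Z}$ be stationary and ergodic, with $|h_n-h_{n-1}|\le1$ and $h_0\notin\cL^2$. Let $\tau_{e_2}$ be the shift and $\tau_{e_1}$ the identity, and take $s_k\equiv1$, $v_{\pm e_1}=\pm(h_0-h_{-1})$, $v_{\pm e_2}=0$. For this shear flow $A=0$. So \eqref{RH} reduces to \eqref{H}, which fails, and (S) holds.

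\medskip\noindent(4) \emph{No ellipticity.}
The discrete Hilbert curve in a square of side $2^n$ visits each site once, and its $i$-th and $j$-th sites are at distance at most $C|i-j|^{1/2}$. View it from a uniformly chosen site, take a weak limit point as $n\to\infty$, and pass to an ergodic component. Since the curve fills dyadic squares one at a time, the result is a single directed path through all of $\Z^2$, with the same bound. The walk which follows this path at rate $1$ is bistochastic and ergodic, and $\bE|X(t)|^2\le Ct$. Any limit law of $t^{-1/2}X(t)$ has compact support. The walk never returns to a site, so its expected time in $B_R$ is $O(R^2)$, and $t^{-1/2}X(t)$ cannot tend to $0$. Hence no central limit theorem holds, not even a degenerate one.

\section{Appendix: relaxed ellipticity}

Here the rates are bistochastic, but we replace their boundedness and ellipticity by the assumption $s_k+s_k^{-1}\in\cL^1$ of \cite{T26}. The walk does not explode, and $\eta$ is still stationary and ergodic. Nothing is assumed about a stream tensor.

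\begin{proposition}
If the annealed laws of $t^{-1/2}X(t)$, $t\ge1$, are tight, then $X=M+Z$, where $M$ satisfies the quenched invariance principle with a non-degenerate covariance, and $t^{-1/2}Z(t)\to0$ in $\bP$-probability.
\end{proposition}

\begin{proof}
For $a\in\R^d$ and $\lambda>0$ let
\[
w=\lambda\int_0^\infty e^{-\lambda t}\,\bE_\omega e^{\ii\sqrt\lambda\,a\cdot X(t)}\,dt,\qquad
\Theta_\lambda(x)=\lambda^{-1/2}\big(e^{\ii\sqrt\lambda\,a\cdot x}T_xw-w\big).
\]
The definition and the backward equation give
\[
\Theta_\lambda(x+y)=\Theta_\lambda(x)+e^{\ii\sqrt\lambda\,a\cdot x}T_x\Theta_\lambda(y),\qquad
\sum_kp_k\Theta_\lambda(k)=\sqrt\lambda\,(w-1).
\]
Consequently $\sum_kp_k|\Theta_\lambda(k)|^2=\lambda^{-1}L|w|^2+2\operatorname{Re}\big(\overline w(1-w)\big)$. Integrating, we get $\sum_k\pi(s_k|\Theta_\lambda(k)|^2)\le2$. Along a sequence $\lambda\to0$, each $\Theta_\lambda(k)$ converges weakly in $L^2(s_k\,d\pi)$, and $\pi(w)\to\mu$. Since $s_k+s_k^{-1}\in\cL^1$ and $p_k\le2s_k$, both $\Theta_\lambda(k)$ and $p_k\Theta_\lambda(k)$ converge weakly in $\cL^1$. The limit is therefore a complex harmonic cocycle $\Theta$ of slope $\ii\mu a$, with $\sum_k\pi(s_k|\Theta(k)|^2)<\infty$.

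By tightness, $\mu\ne0$ for all small $a$. Dividing by $\ii\mu$ and taking real parts and linear combinations, we obtain a harmonic $\Psi(x)=x+\chi(x)$ with $\sum_k\pi(p_k|\Psi(k)|^2)<\infty$, where $\chi$ is an integrable cocycle of slope zero. As in Section \ref{s:llt}, $M(t)=\Psi(X(t))$ satisfies the quenched invariance principle. Its covariance is non-degenerate, because $s_k>0$ and $a\cdot\Psi$ has slope $a$. Finally, \eqref{absorb} holds at each time outside an event of annealed probability at most $2(1-\pi(\Omega_{\eps,n}))$. So $Z(t)=-\chi(X(t))$ is $o(\sqrt t)$ in probability.
\end{proof}

\end{document}
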